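\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal A}
\newcommand{\vA}{\vec{\mathcal A}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Ge}{\varepsilon}
\newcommand{\Gf}{\varphi}
\newcommand{\val}{\operatorname{val}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Hom}{\operatorname{Hom}}
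\newcommand{\End}{\operatorname{End}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\swapnumbers
\newtheorem{thm}{\itshape Theorem}[section]
\newtheorem{lem}[thm]{\itshape Lemma}
\newtheorem{prop}[thm]{\itshape Proposition}
\newtheorem{cor}[thm]{\itshape Corollary}

\begin{document}
\title{Vassiliev Invariants That Come from No $R$-Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that some rational Vassiliev knot invariants are not determined,
to any finite order, by the invariants arising from solutions of the
Yang--Baxter equation which deform the identity, over any commutative ring.
More generally, they are independent of all finite type invariants of long
virtual knots with virtual framing. Thus the extension conjecture of
Goussarov, Polyak and Viro fails even in its framed form, in which all
quantum invariants do extend. The algebraic reason is that the averaging map
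from chord diagrams to arrow diagrams modulo the $6T$-relation has a kernel,
contrary to a conjecture of Polyak.
\end{abstract}

\maketitle

\section{Virtual Framing}

Goussarov, Polyak and Viro \cite{GPV} conjectured that Vassiliev invariants
are restrictions of finite type invariants of long virtual knots, and warned
that a virtual framing might be needed. With such a framing all quantum
invariants extend, and the conjecture amounts to asking whether the
Yang--Baxter equation accounts for the whole of Vassiliev theory. We prove
that it does not.

\subsection{Framed Virtual Knots}
A {\it long virtual knot diagram\/} is a generic immersion $\R\to\R^2$,
standard outside a compact set, in which every double point is either a real
or a virtual crossing. We consider diagrams up to planar isotopy, the second
and third Reidemeister moves, their virtual versions, and the mixed move with
one real and two virtual crossings. Neither the real nor the virtual first
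move is allowed. This is Kauffman's rotational theory \cite{Ka}. The moves
preserve the rotation number, and the classes of rotation number zero form a
monoid $\cK$ under concatenation. We call its elements {\it framed virtual
knots.\/} A classical knot is regarded as an element of $\cK$ by means of a
diagram with zero writhe and zero rotation number.

A {\it semi-virtual\/} crossing is the formal difference of a real crossing
and a virtual one. Let $\cJ_n\subset\Z[\cK]$ be the span of the diagrams with
at least $n$ semi-virtual crossings. An invariant with values in an abelian
group has {\it degree at most $n$\/} if it vanishes on $\cJ_{n+1}$. An
invariant of degree at most $n$ in the sense of \cite{GPV}, or in any version
of the theory with more moves than ours, is also one in this sense.

\subsection{Invariants from $R$-Matrices}\label{sR}
Let $B$ be a commutative ring, $\mathfrak h\subset B$ an ideal, and $V$ a free
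$B$-module of finite rank, possibly $\Z/2$-graded. Consider a state sum of
Reshetikhin--Turaev type, invariant under regular isotopy, which is built from
a solution $R\in\End(V\otimes V)$ of the Yang--Baxter equation and from
matrices for cups and caps. Suppose that $R\equiv1\pmod{\mathfrak h}$. We call
the value of the state sum on a long knot, reduced modulo $\mathfrak h^{n+1}$,
an {\it $R$-matrix invariant of order $n$.\/} The Taylor expansions at $q=1$
of all quantum group invariants are of this form.

The state sum extends to $\cK$ if each virtual crossing is sent to the flip
of tensor factors \cite{Ka}. A semi-virtual crossing then goes to a matrix
with entries in $\mathfrak h$. Hence an $R$-matrix invariant of order $n$
extends to an invariant of $\cK$ of degree at most $n$.

\begin{thm}\label{main}
For every sufficiently large $d$ there is a rational Vassiliev invariant $v$
of degree $d$, vanishing on the unknot, with the following property. For every
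$n$ there is a classical knot $K$ such that $v(K)\ne0$, while no invariant of
framed virtual knots of degree at most $n$, with values in any abelian group,
distinguishes $K$ from the unknot.
\end{thm}

\begin{cor}
The invariant $v$ does not extend to a finite type invariant of long virtual
knots, of any degree, with or without virtual framing. It is not a function
of finitely many $R$-matrix invariants.\qed
\end{cor}

The knot $K$ depends on $n$, so the theorem does not decide whether finite
type invariants separate knots. We have not computed the least possible $d$.

\subsection{Chord Diagrams Versus Arrow Diagrams}
Let $\cA$ be the $\Q$-algebra of chord diagrams on a line modulo the
$4T$-relation \cite{BN}. An {\it arrow diagram\/} is a chord diagram with
oriented chords. Write $r_{ij}$ for an arrow from the $i$-th to the $j$-th of
three disjoint segments of the line, and put
$$[\![r,r]\!]=[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}].$$
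The $6T$-relation is the classical Yang--Baxter equation $[\![r,r]\!]=0$. Let
$\vA$ be the $\Q$-algebra of arrow diagrams on a line modulo this relation
alone \cite{Po}. Replacing every chord by the sum of its two orientations
defines the {\it averaging map\/} $\av:\cA\to\vA$. Polyak conjectured that it
is injective, see \cite[Section 2.7]{Oh}. Theorem \ref{main} will be deduced
from the failure of this conjecture.

\begin{thm}\label{kernel}
The kernel of $\av:\cA\to\vA$ contains a non-zero primitive element of every
sufficiently large degree.
\end{thm}

\subsection{Vogel's Results on Invariants from Lie Algebras}
The low degrees give no hint of these theorems. Virtual invariants of small
degree were studied in \cite{GPV}, \cite{BHLR} and \cite{IKT}, and Kneissler
\cite{Kn} showed that up to degree $12$ all rational Vassiliev invariants come
from the Lie algebras $\mathfrak{gl}$ and $\fso$.

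Vogel \cite{Vo} discovered that in high degrees semisimple Lie superalgebras
do not give all weight systems; see also Lieberum \cite{Li}, and \cite{KMS}
for a discussion in connection with the Yang--Baxter equation. He also found
a zero divisor $P$ in his algebra $\Lambda$, which Patureau-Mirand \cite{PM}
used to show that the hair map is not injective. Our elements of the kernel
are multiples of $P$ too. Results on Lie superalgebras over a field do not,
however, imply Theorem \ref{kernel}. A linear form on $\vA$ need not come from
such an algebra, and solutions of the Yang--Baxter equation over rings with
nilpotents are not classified.

\subsection{Scheme of the Proof}
The element which we kill is a multiple of the wheel with two legs. Its
non-triviality in $\cA$ is detected by the Lie superalgebra $\fd$ of type
$D(2,1)$ with generic parameters, although its value in $\fd$ is zero. In
Section \ref{sRed} we show that, once suitable elements of $\Lambda$ are
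inverted, connected Jacobi diagrams are governed by $\fd$. In Section
\ref{sKer} we deduce that if all the multiples in question survived in $\vA$,
there would be a $\fd$-invariant integral of non-zero total mass on the
superspace of classical $r$-matrices of $\fd$. No such integral exists,
because an odd element of $\fd$ acts on this space without fixed points. In
Section \ref{sKnots} we pass from diagrams to knots by Etingof--Kazhdan
quantization.

Several ideas are borrowed. Extremal elements are studied in \cite{CSUW}, and
Landsberg and Manivel \cite{LMa} related the grading defined by such an
element to Vogel's parameters. Evaluating a closed diagram by cutting it open,
and comparing two ways to cut, is the idea behind modified traces \cite{GKP}.
The vanishing of integrals in the presence of an odd symmetry without fixed
points is the localization principle of \cite{SZ}.

\section{Jacobi Diagrams}\label{sJD}

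\subsection{Vogel's Algebra}\label{sVA}
A {\it Jacobi diagram\/} with $n$ legs is a graph with $n$ numbered univalent
vertices, whose other vertices are trivalent and cyclically oriented. Diagrams
are taken modulo the AS and IHX relations. A Lie superalgebra with a {\it
metric\/} (an even non-degenerate invariant supersymmetric form) assigns to a
diagram an invariant tensor, its {\it value.\/}

Let $F_n$ be the $\Q$-span of the connected diagrams with $n$ legs and at
least one trivalent vertex. Denote by $\Gf\in F_3$ the tripod, by
$\kappa\in F_2$ the wheel with two legs, and by $\theta\in F_0$ the theta
graph. The value of $\kappa$ is the Killing form. Let $\psi\in F_4$ be the
H-shaped diagram, regarded as the operator
$$\psi(x\otimes y)=\sum[x,x_a]\otimes[x^a,y],$$
where $x_a$, $x^a$ are dual bases. Its powers $\psi^j$, $j\ge1$, are ladders.
We use the following results of Vogel \cite{Vo}.

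\smallskip
(V1) $F_1=0$. The totally antisymmetric elements of $F_3$ form a commutative
graded algebra $\Lambda$ with unit $\Gf$. It acts on each $F_n$ by insertion
at an arbitrary trivalent vertex. The modules $F_0$ and $F_2$ are freely
generated by $\theta$ and $\kappa$. Attaching $\kappa$ to a leg of $\Gf$ gives
an element $2t\in\Lambda$ of degree $1$. Deleting a vertex from the closure of
$\psi^{j+1}$, a prism, gives an element $x_j\in\Lambda$ of degree $j$.

(V2) For $\fsl_\ell$ and $\fso_\ell$ with $\ell$ large, and for the
superalgebras of type $D(2,1)$, the value of $\lambda\in\Lambda$ is
$\chi(\lambda)$ times the value of $\Gf$, where $\chi$ is a character. The
operator $\psi$ acts by $2\chi(t)$ on the Casimir tensor. On the orthogonal
complement of this tensor in the symmetric square one has
$(\psi-\alpha)(\psi-\beta)(\psi-\gamma)=0$, where $\alpha,\beta,\gamma$ are
Vogel's parameters. With $\tau=\alpha+\beta+\gamma$,
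$\sigma=\alpha\beta+\beta\gamma+\gamma\alpha+2\tau^2$ and
$\omega=\alpha\beta\gamma+\tau\sigma$,
$$\chi(t)=\tau,\qquad \chi(x_3)=4\tau^3-\tfrac32\omega,\qquad
\chi(x_5)=12\tau^5-\tfrac{17}2\tau^2\omega+\tfrac32\sigma\omega.$$

(V3) There is $P\in\Lambda$ such that $tP=0$, while $\chi(P)\ne0$ for the
generic superalgebra of type $D(2,1)$. See \cite[Section 8]{Vo} and \cite{PM}.
\smallskip

We also need a special case of Kneissler's theorem \cite{Kn} quoted above,
which was established by computer.

\smallskip
(K) A totally symmetric element of $F_4$ with at most $24$ vertices is zero if
its values for $\fsl_\ell$ and $\fso_\ell$ vanish for all large $\ell$.

\subsection{The Superalgebra $\fd$}\label{sD}
From now on $\alpha,\beta$ are independent variables, $\gamma=-\alpha-\beta$,
and $\kk$ is an algebraic closure of $\Q(\alpha,\beta)$. Let $\fd$ be the
superalgebra of type $D(2,1)$ over $\kk$ with these parameters. Its even part
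is $\fsl_2\oplus\fsl_2\oplus\fsl_2$, with the metric
$$-\tfrac2\alpha\tr(xy),\qquad-\tfrac2\beta\tr(xy),\qquad-\tfrac2\gamma\tr(xy)$$
on the three summands, and its odd part is $\kk^2\otimes\kk^2\otimes\kk^2$. The
roots are $\pm2\Ge_i$ and $\pm\Ge_1\pm\Ge_2\pm\Ge_3$. The $\Ge_i$ are
orthogonal, with squares proportional to $\alpha,\beta,\gamma$. The algebra
$\fd$ is simple, has superdimension $9-8=1$, and its Killing form is zero.

Henceforth $\chi$ is the character of $\fd$, and $\val D$ is the value of $D$
in $\fd$. We write $\Gf$ for $\val\Gf$ as well. Note that $\chi(t)=0$, while
$\chi(x_3)$ and $\chi(x_5)$ are algebraically independent. For a
$\Lambda$-module $M$ put
$$\bar M=\kk\otimes_{\Q[t,x_3,x_5]}M,$$
where $t,x_3,x_5$ act on $\kk$ through $\chi$. Then $\val$ is defined on
$\bar F_n$, and $\chi$ on $\bar\Lambda$.

\begin{lem}\label{cubic}
In $\bar F_4$ we have $\psi^4(\psi-\alpha)(\psi-\beta)(\psi-\gamma)=0$.
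\end{lem}

\begin{proof}
By IHX, on an antisymmetric pair of legs $\psi$ is a multiple of the bracket
followed by its transpose. Hence $\psi^2$ contains $\kappa$ there, and
vanishes modulo $t$. It remains to treat a symmetric pair.

By (V2) there are polynomials $\omega_3,\omega_5$ in $t,x_3,x_5$ on which all
the characters in (V2) take the values $\omega$ and $\sigma\omega$. Let
$Z\in F_4$ be the element
$$\psi(\psi-2t)\bigl(\omega_3\psi^3-t\omega_3\psi^2
+(\omega_5-2t^2\omega_3)\psi-(\omega_3^2-t\omega_5)\bigr),$$
symmetrized in the first two legs. It has $20$ vertices, and by (V2) its values
for $\fsl_\ell$ and $\fso_\ell$ vanish. By (K), the total symmetrizations of
$Z$, $\psi Z$ and $\psi^2Z$ are zero.

Let $M\subset F_4/tF_4$ be the subspace fixed by the Klein four-group. It
contains $Z$. Let $\psi_{ij}$ denote $\psi$ applied to the legs $i,j$. By IHX,
$\sum_{j\ne i}\psi_{ij}=2t=0$ for each $i$. Therefore $\psi_{12}=\psi_{34}$, so
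that $\psi=\psi_{12}$ preserves $M$, and
\begin{equation}\label{eqSum}
\psi_{12}+\psi_{13}+\psi_{23}=0.
\end{equation}
As a representation of $S_3$, we have $M=M_+\oplus M_-\oplus(M'\otimes U)$,
where $M_\pm$ are the totally symmetric and antisymmetric parts and $U$ is the
two-dimensional irreducible representation. Let $U_\pm\subset U$ be the
eigenlines of the transposition $(12)$.

If $Y$ is antisymmetric in the first two legs, then $\psi Y$ is obtained by
attaching a tripod to one leg of an element of $F_3$. Its total
antisymmetrization is the Chevalley--Eilenberg differential of an invariant
$3$-form, which is zero by IHX. So $\psi$ preserves $M'\otimes U_-$, and acts
there by an operator $c\in\End M'$ with $c^2=0$. Project \eqref{eqSum} to
$M'\otimes U$ and take the trace over $U$. This shows that $\psi$ acts on
$M'\otimes U_+$ by $-c$, modulo $M_+$. Since $Z$, $\psi Z$ and $\psi^2Z$ all
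lie in $M'\otimes U_+$, we get $\psi^2Z=c^2Z=0$. In $\bar F_4$ this is the
required relation multiplied by $\alpha\beta\gamma$.
\end{proof}

\subsection{Connected Versus Disconnected Diagrams}
Let $V_n\subset\fd^{\otimes n}$ be the span of the values of all diagrams with
$n$ legs, connected or not. We denote the gluing of legs, and the corresponding
contraction of tensors, by a dot.

\begin{lem}\label{connect}
The value of any diagram with $n$ legs which has a trivalent vertex lies in
$\val\bar F_n$.
\end{lem}

\begin{proof}
Let $\pi_1,\pi_2,\pi_3$ be the three ways to join four legs in pairs. Since
$\fd$ has superdimension $1$, one of them, say $\pi_3$, gives the projection
onto the Casimir tensor. By (V2),
$(\psi-\alpha)(\psi-\beta)(\psi-\gamma)=-\alpha\beta\gamma\,\pi_3$ on
$S^2\fd$. Hence the value of $\frac12(\pi_1+\pi_2)-\pi_3$ lies in
$\val\bar F_4$, and by symmetry so do the values of all $\pi_i-\pi_j$.

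A closed component contributes a scalar factor, which is zero if the component
has a trivalent vertex. So assume that there are no closed components.
Inserting $x_3/\chi(x_3)$, we may assume that some component has a
non-separating edge. Cut this edge and an edge of another component, and rejoin
the four ends so as to merge the two components. This changes the value by that
of a combination of diagrams in which the four ends are joined by an element of
$\bar F_4$. All the new diagrams have fewer components, and we conclude by
induction.
\end{proof}

The operator $\val\psi^2$ is a linear combination of the projections of
$\fd\otimes\fd$ onto the eigenspaces of $\psi$ with eigenvalues
$\alpha,\beta,\gamma$. The diagram $x_3$ contains $\psi^2$, and
$\chi(x_3)\ne0$. Remove $\psi^2$ from $x_3$, apply Lemma \ref{connect} to what
remains, and antisymmetrize the three legs of $x_3$. The contraction of the
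result with each of the three projections is a multiple of $\Gf$, and at least
one of these multiples is non-zero. After renaming the parameters we obtain the
following.

\begin{lem}\label{gadget}
Let $\Pi$ be the projection for the eigenvalue $\alpha$. There is
$G\in\bar F_7$, antisymmetric in its first three legs, such that
$\val G\cdot\Pi=\Gf$.\qed
\end{lem}

We denote by $e_0,h_0,f_0$ the standard basis of the first summand
$\fsl_2\subset\fd$.

\section{Reduction to the Superalgebra $\fd$}\label{sRed}

This section is occupied by the proof of the next proposition.

\begin{prop}\label{rigid}
{\rm(a)} Let $D\in\bar F_n$, $n\ge3$, and $\val D=0$. Then there is
$\lambda\in\bar\Lambda$ with $\chi(\lambda)\ne0$ such that gluing one leg of
$\lambda$ to the first leg of $D$ gives zero in $\bar F_{n+1}$.

{\rm(b)} For every non-zero $x\in V_n$ there is $Z\in\bar F_{n+3}$ such that
$\val Z\cdot x=\Gf$.
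\end{prop}

\subsection{The Universal Lie Algebra}
Let $\cC$ be the symmetric tensor category with objects $\fg^{\otimes n}$ whose
morphisms are $\kk$-linear combinations of Jacobi diagrams, modulo the local
relations
$$\kappa=0,\qquad x_3=\chi(x_3)\Gf,\qquad x_5=\chi(x_5)\Gf,$$
and with closed components replaced by their values in $\fd$. The relations
preserve the partition of the legs into components. So for $n\ge3$ the
connected diagrams span a direct summand of $\Hom(1,\fg^{\otimes n})$ equal to
$\bar F_n$. The object $\fg$ is a Lie algebra with a metric, and $\val$ is a
tensor functor which takes it to $\fd$.

We enlarge $\cC$ to the category of linear presheaves on it. This is an abelian
tensor category with all colimits, and $\val$ extends to it. As usual, we write
identities between morphisms in terms of elements: a formula stands for the
corresponding multilinear identity, and $\sum x_a\otimes x^a$ for the inverse
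of the metric. By saying that the {\it spectrum\/} of an endomorphism lies in a
finite set we mean that it is annihilated by a non-zero polynomial with roots
in that set.

Since $\kappa=0$, the operator $\Psi=\sum_{i<j}\psi_{ij}$ on $\fg^{\otimes n}$
is $-\frac12$ times the Casimir operator. It commutes with all morphisms, and
therefore acts naturally on all objects.

\subsection{Extremal Elements}\label{sExt}
By invariance of the metric,
\begin{equation}\label{eqPsi}
(\psi(x\otimes y),z\otimes u)=([z,x],[y,u]).
\end{equation}
So the equation $\psi(e\otimes e)=\alpha\,e\otimes e$ means that
\begin{equation}\label{eqExt}
[e,[e,x]]=\alpha(e,x)e\quad\text{for all }x.
\end{equation}
An example is $e_0\in\fd$. We adjoin such an element to $\fg$.

Let $I\subset\fg\otimes\fg$ be the image of $\psi-\alpha$. By Lemma
\ref{cubic}, it is a direct summand on which the spectrum of $\psi$ lies in
$\{0,\beta,\gamma\}$. Since $\psi^2=0$ on $\bigwedge^2\fg$, we have
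$I=\bigwedge^2\fg\oplus I_+$ with $I_+\subset S^2\fg$. Let
$\cO=\bigoplus\cO_m$ be the quotient of the tensor algebra of $\fg$ by the
ideal generated by $I$. This is the commutative algebra of polynomial functions
of an element $e$ subject to \eqref{eqExt}. The operator $\Psi$ acts on $\cO_m$
by $\binom m2\alpha$.

\begin{lem}\label{split}
For $m\ge1$, the spectrum of $\Psi$ on the kernel of the multiplication
$\cO_m\otimes\fg\to\cO_{m+1}$ lies in a finite set which does not contain
$\binom{m+1}2\alpha$.
\end{lem}

\begin{proof}
Regard $\cO\otimes\fg$ as the module of $\fg$-valued functions $z(e)$. The
multiplication is $z\mapsto(e,z)$. Its kernel $K$ is generated over $\cO$ by
the functions $Ae$, $A\in I$, where $Ae$ is the contraction of $e$ with the
first factor of $A$. Define $\Xi=\Psi-\binom m2\alpha$ on $\cO_m\otimes\fg$. For
$m=1$ this is $\psi$. In general it is induced by $\sum_i\psi_{i,m+1}$, whence
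\begin{equation}\label{eqLeib}
\Xi\bigl((e,\xi)z\bigr)=(e,\xi)\,\Xi z+[[e,\xi],z],\qquad\xi\in\fg.
\end{equation}
Consider the submodules
$$K_1=[e,\cO\otimes\fg]\ \subset\ K_2=K_1+\cO\cdot I_+e\ \subset\ K.$$

The part of $K_1$ of degree $m$ is a quotient of $\cO_{m-1}\otimes\fg$, so the
spectrum of $\Psi$ on it is contained in that on $\cO_{m-1}\otimes\fg$.

If $A\in I_+$, then $([e,Ae],\xi)=-\frac12(\xi\cdot A,e\otimes e)=0$, because
$I_+$ is stable under $\fg$. So for $z\in\cO\cdot I_+e$ we have $[e,z]=0$ and
$[[e,\xi],z]=[e,[\xi,z]]\in K_1$. By \eqref{eqLeib}, $\Xi$ is $\cO$-linear on
$K_2/K_1$, and its spectrum there lies in $\{0,\beta,\gamma\}$.

Finally, for $A=(\psi-\alpha)(\xi\otimes z+z\otimes\xi)$ we have
$$Ae=[[e,\xi],z]+[[e,z],\xi]-\alpha(e,\xi)z-\alpha(e,z)\xi.$$
The first two terms differ by $[e,[\xi,z]]\in K_1$. Therefore
$$2[[e,\xi],z]\equiv\alpha(e,\xi)z+\alpha(e,z)\xi\pmod{K_2}$$
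for $z\in\fg$, and by linearity for all $z\in\cO\otimes\fg$. For $z\in K$ the
last term vanishes. The module $K/K_2$ is generated by $\bigwedge^2\fg$ in
degree $1$, where $\Xi^2=0$. By \eqref{eqLeib}, the spectrum of $\Xi$ on its
part of degree $m$ lies in $\{(m-1)\alpha/2\}$.

On $\cO_0\otimes\fg$ we have $\Psi=0$. By induction on $m$, each point of the
spectrum of $\Psi$ on the part of $K$ of degree $m$ either lies outside
$\Q\alpha$, or equals $c\alpha$ with $c<\binom{m+1}2$.
\end{proof}

Thus $\cO_{m+1}$ is identified with the generalized eigenspace of $\Psi$ in
$\cO_m\otimes\fg$ for the eigenvalue $\binom{m+1}2\alpha$. Inductively, $\cO_m$
becomes a direct summand of $\fg^{\otimes m}$. Let
$p_m\in\End\fg^{\otimes m}$ be the corresponding idempotent. It has the same
kernel as the quotient map to $\cO_m$, and $\val p_2=\Pi$.

\begin{lem}\label{values}
For $m\ge2$ the image of $\val p_m$ is the simple $\fd$-module $L_m$ generated
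by $e_0^{\otimes m}$. The partial trace of $\val p_m$ over the last $m-2$
factors is a non-zero multiple of $\Pi$.
\end{lem}

\begin{proof}
Take $2\Ge_i$ and $\Ge_1\pm\Ge_2\pm\Ge_3$ as positive roots, so that
$\rho=(-1,1,1)$. On a module of highest weight $(l_1,l_2,l_3)-\rho$, the
Casimir operator is a fixed non-zero multiple of
$\alpha l_1^2+\beta l_2^2+\gamma l_3^2$. Let $L_m$ be the simple module of
highest weight $(2m,0,0)$. In particular, $L_1=\fd$. For $m\ge2$ we have
$(2m-1)\alpha\pm\beta\pm\gamma\ne0$, so $L_m$ is typical. By \cite{Kac}, it is
projective and injective among finite-dimensional modules.

The module $L_m\otimes\fd$ has a filtration by highest weight modules with
highest weights $(2m,0,0)+\mu$, where $\mu$ runs over the weights of $\fd$. If
such a module has the same Casimir eigenvalue as $L_{m+1}$, then
$$(2m-1+\mu_1)^2-(1+\mu_3)^2=(2m+1)^2-1,$$
which forces $\mu=(2,0,0)$. So the generalized eigenspace for this eigenvalue
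is a highest weight module with the projective quotient $L_{m+1}$, and hence
equals $L_{m+1}$. This proves the first assertion by induction. It also shows
that $\Hom(L_{m+1}\otimes\fd,L_m)=\Hom(L_{m+1},L_m\otimes\fd)$ is
one-dimensional.

The partial trace of $\val p_{m+1}$ over the last factor is the composition of
two non-zero maps $L_m\to L_{m+1}\otimes\fd\to L_m$. For $m\ge2$ the first has
a left inverse, since $L_m$ is simple and injective. The second is a non-zero
multiple of this inverse. So the composition is a non-zero scalar.
\end{proof}

\subsection{Localization}\label{sLoc}
The algebra $\cO\otimes S\fg$ consists of functions of $e$ and of an
unconstrained element $y\in\fg$. Call a scalar
$u:1\to\cO_m\otimes S^m\fg$ {\it admissible\/} if its value at
$(e,y)=(e_0,f_0)$ is non-zero. For example, $(e,y)^m$ is admissible.

Such a scalar is the same as a morphism $S^m\fg\to\cO_m$, and so defines
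$\hat u\in\End\fg^{\otimes m}$. The weight $(2m,0,0)$ occurs once in
$\fd^{\otimes m}$, so $\Hom(\fd^{\otimes m},L_m)$ is one-dimensional. Hence
\begin{equation}\label{eqAdm}
\val\hat u\ \text{ is a non-zero multiple of }\val p_m
\quad\text{if $u$ is admissible.}
\end{equation}

Let $\cR$ be obtained from $\cO\otimes S\fg$ by inverting all admissible
scalars. We now work with $\cR$-modules, and put $\fg_\cR=\cR\otimes\fg$.
Evaluation at $(e_0,f_0)$ is a tensor functor from $\cR$-modules to super
vector spaces, which we call {\it specialization.\/} A scalar of degree zero in
both $e$ and $y$ is invertible in $\cR$ if its specialization is non-zero.

Rescale $y$ so that $\alpha(e,y)=-2$, and put $h=[e,y]$ and $E=\ad e$. By
\eqref{eqExt}, $[h,e]=2e$ and $E^3=0$. The usual proof of the Jacobson--Morozov
lemma applies. Namely, $\ad h-j$ maps $\ker E\cap\im E^j$ into
$\ker E\cap\im E^{j+1}$, so $\ad h+2$ is invertible on $\ker E$, and
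$$f=y-(\ad h+2)^{-1}([h,y]+2y)$$
completes $e,h$ to an $\fsl_2$-triple. It specializes to $e_0,h_0,f_0$.

The quotient of $U(\fsl_2)$ by the ideal $(e^3)$ is the product of the matrix
algebras of sizes $1$, $2$ and $3$. Since the image of $E^2$ is $\cR e$, we get
an orthogonal decomposition
$$\fg_\cR=(\fsl_2\otimes\cR)\oplus\fp\oplus\fk,\qquad\fp=\kk^2\otimes W,$$
where $\fk$ is the centralizer of the triple. The projections onto the summands
have degree zero in $e$ and in $y$. The metric on $\fsl_2$ is
$-\frac2\alpha\tr(xy)$. Let $\Ge_\pm$ be the standard basis of $\kk^2$, with
symplectic product $\Ge_+\wedge\Ge_-=1$. The metric on $\fp$ is the product of
this form and a symplectic form $\la\ ,\ \ra$ on $W$. The Killing form
vanishes, so $\tr(\ad h)^2=8+2\dim W=0$ and
$$\dim W=-4.$$

\subsection{The Action of $\fk$ on $W$}
Identify $v\otimes w\in W\otimes W$ with the operator
$u\mapsto\la w,u\ra v$. Then $\fsp(W)$ is spanned by the elements
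$vw=v\otimes w+w\otimes v$. For $Z\in\End W$, let $Z_+$ be its component in
$\fsp(W)$. Let $\pi:\fk\to\fsp(W)$ be the action, and let
$\pi^*Z=\sum\tr(x_aZ)x^a$ be its adjoint. Here and below $x_a,x^a$ are dual
bases of $\fk$. We write $N$ both for $\pi^*\pi$ and for $\pi\pi^*$. These
operators are self-adjoint and commute with the action of $\fk$.

\begin{lem}\label{bianchi}
The form $q(v,v',w,w')=\tr\bigl((N+\frac\alpha2)(vv')\circ ww'\bigr)$ is
totally symmetric. For $Z\in\End W$,
\begin{equation}\label{eqStar}
\sum x_aZx^a=(\alpha+N)Z_+-\tfrac\alpha4(Z+\tr Z).
\end{equation}
\end{lem}

\begin{proof}
Put $b(v,v';w,w')=\sum\la x_av,v'\ra\la x^aw,w'\ra$. For elements of $\fp$ we
have $([x,z],[y,u])=\sum(X_ax,z)(X^ay,u)$, where the sum is over dual bases of
$\fsl_2\oplus\fk$. The $\fsl_2$-part of $\sum X_a\otimes X^a$ acts on
$\kk^2\otimes\kk^2$ by $-\frac\alpha2(\text{flip}-\frac12)$. So the Jacobi
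identity for $\Ge_+\otimes v$, $\Ge_+\otimes v'$, $\Ge_-\otimes w$, paired with
$\Ge_-\otimes w'$, reads
\begin{multline*}
b(v',w;v,w')-b(v,w;v',w')\\
=\tfrac\alpha4\bigl(\la v',w\ra\la v,w'\ra-\la v,w\ra\la v',w'\ra
-2\la v,v'\ra\la w,w'\ra\bigr).
\end{multline*}
Since $\tr(X\circ vw)=-2\la Xv,w\ra$ for $X\in\fsp(W)$, we have
$$q(v,v',w,w')=4b(v,v';w,w')
-\alpha\bigl(\la v,w\ra\la v',w'\ra+\la v,w'\ra\la v',w\ra\bigr).$$
The identity above says that $q(v',w,v,w')=q(v,w,v',w')$. Together with the
evident symmetries of $q$, this proves the first assertion. Now put
$Z=v\otimes w$ in \eqref{eqStar}, apply both sides to $w'$ and pair with $v'$.
The result is the same identity with $(v,v',w)$ replaced by $(v',w,v)$.
\end{proof}

\begin{lem}\label{spectrum}
On $\fk$ we have $N^4(N-\beta)(N-\gamma)=0$.
\end{lem}

\begin{proof}
There are two kinds of highest weight vectors of weight $2$ for $\fsl_2$ in
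$S^2\fg_\cR$. For $Z\in\fsp(W)\subset W\otimes W$, let $\widehat Z$ be the
corresponding element of $(\Ge_+\otimes W)^{\otimes2}$. For $X\in\fk$, put
$\widetilde X=e\otimes X+X\otimes e$. We claim that
$$\psi\widetilde X=2\,\widehat{\pi X},\qquad
\psi\widehat Z=\widehat{(\alpha+N)Z}-\tfrac\alpha2\,\widetilde{\pi^*Z}.$$
Indeed, $\psi\widetilde X\in\fp\otimes\fp$, and by \eqref{eqPsi} its product
with $(\Ge_-\otimes v)\otimes(\Ge_-\otimes w)$ is $2\la Xv,w\ra$. In
$\psi\widehat Z$, the basis of $\fsl_2$ contributes $\frac\alpha4\widehat Z$.
The basis of $\fk$ contributes the left side of \eqref{eqStar}, which is
$(\frac{3\alpha}4+N)Z$. The remaining term is found by pairing with $f\otimes Y$,
$Y\in\fk$, because $(\widehat Z,\psi(f\otimes Y))=\tr(YZ)$ and
$(e,f)=-2/\alpha$.

It follows that the injective map
$j(X)=(\psi-\alpha)\widetilde X=2\widehat{\pi X}-\alpha\widetilde X$ satisfies
$\psi j=jN$. By Lemma \ref{cubic}, $\psi^4(\psi-\beta)(\psi-\gamma)j=0$.
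\end{proof}

Hence $\fk=\fk_\beta\oplus\fk_\gamma\oplus\fk_0$, an orthogonal sum of
commuting ideals, the generalized eigenspaces of $N$. Correspondingly,
$$\fsp(W)=\pi\fk_\beta\oplus\pi\fk_\gamma\oplus\fm,$$
where $N$ is nilpotent on $\fm$. The map $\pi$ is injective on
$\fk_\beta\oplus\fk_\gamma$ and takes $\fk_0$ into $\fm$. Under specialization
$W$ becomes the odd space $\kk^2\otimes\kk^2$, and $\fk_\beta$, $\fk_\gamma$
become the second and third summands $\fsl_2$ of $\fd$.

\begin{lem}\label{anti}
If $Z\in\End W$ anticommutes with all of $\fk_\beta$, or with all of
$\fk_\gamma$, then $Z=0$.
\end{lem}

\begin{proof}
Consider the operator $C=\sum[x_a,x_b][x^a,x^b]$ on $W$, where now the sum is
over $\fk_\beta$. It is self-adjoint and commutes with $\fk$. Formula
\eqref{eqStar} for $Z=1$ shows that the Casimir operator of $\fk$ acts on $W$
by $\frac{3\alpha}4$. The same formula for $Z=C$ then gives
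$\frac{3\alpha}4C=-\frac\alpha4(C+\tr C)$. So $C$ is a scalar. It has degree
zero and a non-zero specialization, so it is invertible.

If $Z$ anticommutes with $\fk_\beta$, then it both commutes and anticommutes
with $[X,X']$ for $X,X'\in\fk_\beta$. Hence $[X,X']Z=0$, so $CZ=0$ and $Z=0$.
The case of $\fk_\gamma$ is the same.
\end{proof}

\begin{lem}\label{mzero}
$\fm=0$.
\end{lem}

\begin{proof}
Let $X\in\fk_\beta$, $Y\in\fk_\gamma$ and $Z\in\fm$. Since the two ideals
commute, $\sum[[x_a,X],Y]Zx^a=0$. Expand this and apply \eqref{eqStar} to
$XYZ$, $YZ$, $XZ$ and $Z$. All four have trace zero: $XZ$ and $YZ$ by
orthogonality of the eigenspaces of $N$, and $XYZ$ and $Z$ because $XY$ is
self-adjoint and $Z$ is skew-adjoint. Put $B=\alpha+N$ and
$$S(Z)=XYZ+ZXY,\qquad S'(Z)=XZY+YZX.$$
Since $B$ commutes with $\ad X$ and $\ad Y$, the result is $BS+S'B=0$ on $\fm$.
Moreover $S-S'=\ad X\ad Y$ commutes with $B$, so $SB+BS'=0$ as well. Thus
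$T=S+S'$ satisfies $BT+TB=0$.

The spectrum of $T\mapsto BT+TB$ on maps $\fm\to\fsp(W)$ lies in
$\{2\alpha,\,2\alpha+\beta,\,2\alpha+\gamma\}$, which does not contain $0$.
Hence $T=0$. This says that $YZ+ZY$ anticommutes with every $X\in\fk_\beta$.
Applying Lemma \ref{anti} twice, we get first $YZ+ZY=0$ and then $Z=0$.
\end{proof}

\subsection{Recognition of $\fd$}
The last two summands $\fsl_2\subset\fd$ make $\fd$ a representation of
$SO_4$. Let $\mathcal S$ be the semisimple category of finite-dimensional
representations of $SO_4$ in super vector spaces on which $-1$ acts by the
parity.

\begin{lem}\label{recog}
The algebra $\fg_\cR$ is an orthogonal sum of ideals $\fg_1\oplus\fk_0$, with
$e\in\fg_1$. There is a linear symmetric tensor functor $\Theta$ from
$\mathcal S$ to $\cR$-modules which takes $\fd$, with its bracket and metric,
to $\fg_1$.
\end{lem}

\begin{proof}
By Lemma \ref{mzero}, $\fk_0$ acts trivially on $W$, so it is an ideal. Its
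orthogonal complement is
$\fg_1=(\fsl_2\otimes\cR)\oplus(\kk^2\otimes W)\oplus\fsp(W)$. The metric on
the last summand is $\tr(N^{-1}X\circ Y)$, and the bracket of two elements of
$\fp$ is determined by invariance. So the bracket and the metric of $\fg_1$ are
given by universal formulas in $\la\ ,\ \ra$ and $q$. By specialization, the
same formulas describe $\fd$.

The eigenvalues of $N+\frac\alpha2$ are $\pm\frac12(\beta-\gamma)$, and
$\dim\fsp(W)=6$. So the full contraction of $q$ with itself is a non-zero
rational multiple of $(\beta-\gamma)^2$.

Regard $q$ as a quartic function of $u\in W$. It is invariant under
$\pi\fk=\fsp(W)$, that is,
$\la v,u\ra\,\partial_{v'}q+\la v',u\ra\,\partial_vq=0$. Setting $v'=u$, we
find that $lq=0$ for every linear function $l$. Let $\Delta$ be the
differential operator of order four with constant coefficients dual to $q$. Its
iterated commutator with four linear functions is the constant
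$\Delta(l_1l_2l_3l_4)$. When this commutator is applied to $q$, only one term
survives, and we get
$$\Delta(l_1l_2l_3l_4)\,q=(\Delta q)\,l_1l_2l_3l_4,\qquad
\Delta q\in\kk\smallsetminus0.$$
So the symmetrizer of $W^{\otimes4}$ is a multiple of $q\otimes q$. Since
$lq=0$, it follows also that $S^5W=0$.

By the first and second fundamental theorems for $SO_4$ \cite{We}, the category
$\mathcal S$ is generated by the standard representation, placed in odd degree,
with its scalar product and volume form. The defining relations are exactly
those we have obtained: $\dim W=-4$, $S^5W=0$, $lq=0$, and the formula for
$q\otimes q$. This defines $\Theta$.
\end{proof}

\subsection{Proof of Proposition \ref{rigid}}
(a) Glue the first leg of $D$ to the first leg of the element $G$ of Lemma
\ref{gadget}. The result $D'$ is connected and has value zero. In
$\fg_\cR=\fg_1\oplus\fk_0$ a connected diagram has no components which mix the
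two ideals, and by Lemma \ref{recog} the component of $D'$ in $\fg_1$ is
$\Theta(\val D')=0$. So $D'$ vanishes over $\cR$ as soon as $e$ is put on one
of its legs.

Regard $D'$ as a morphism to $\fg\otimes\fg$, using those two legs of $G$ to
which the input of $\Pi$ is glued in Lemma \ref{gadget}, and put $e$ on both.
The result is annihilated, already over $\cO\otimes S\fg$, by an admissible
scalar $u$ of some degree $m$. In other words,
$p_{m+2}\circ(D'\otimes\hat u)=0$ in $\cC$. Let $T\in\End(\fg\otimes\fg)$ be
the partial trace of $p_{m+2}\circ(1\otimes\hat u)$ over the last $m$ factors.
Then $T\circ D'=0$.

Since $p_{m+2}\circ(1\otimes p_m)=p_{m+2}$, it follows from \eqref{eqAdm} and
Lemma \ref{values} that $\val T$ is a non-zero multiple of $\Pi$. So
$\lambda=G\cdot T\in\bar\Lambda$ has $\chi(\lambda)\ne0$. Gluing it to $D$
gives a connected element which is zero in $\cC$, and hence in $\bar F_{n+1}$.

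(b) Let $x=\val X$, where $X:1\to\fg^{\otimes n}$. Over $\cR$, the component of
$X$ in $\fg_1^{\otimes n}$ is $\Theta(x)$. It has a left inverse, because
$\mathcal S$ is semisimple. Clearing denominators, we find that some admissible
scalar $u$, of degree $m\ge2$, factors through $X$. So $\hat u$ is obtained by
gluing a combination of diagrams to $X$. Take the partial trace over $m-2$
factors, glue $G$, and pass to values. By \eqref{eqAdm} and Lemmas
\ref{values} and \ref{gadget}, we get $\Gf=\val Z\cdot x$, where $Z$ is a
combination of diagrams containing $G$. By Lemma \ref{connect}, $Z$ can be
chosen in $\bar F_{n+3}$.\qed

\section{The Kernel of the Averaging Map}\label{sKer}

\subsection{From Jacobi Diagrams to Arrow Diagrams}
Put $s_{ij}=r_{ij}+r_{ji}$ and $a_{ij}=r_{ij}-r_{ji}$. Thus $s$ is an averaged
chord. The sum of two $6T$-relations gives
\begin{equation}\label{eqInv}
[s_{12},x_1+x_2]=0,
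\end{equation}
where $x_i$ is an end of some other arrow, placed on the $i$-th segment. Hence
\eqref{eqInv} holds also when $x$ is an iterated commutator of ends of arrows.
Substitute $r=\frac12(s+a)$ in the $6T$-relation. By \eqref{eqInv} the mixed
terms cancel, and we get
\begin{equation}\label{eqYB}
[\![a,a]\!]+[s_{13},s_{23}]=0.
\end{equation}

Let $D$ be a diagram in $F_{2+2m}$, with its last $2m$ legs grouped in pairs.
We define $\Gamma(D)\in\vA$ in the way in which Jacobi diagrams are evaluated
in a Lie algebra with a Casimir tensor, cf.\ \cite{HV}. Put a copy of $a$ on
each pair of legs. Choose a spanning tree on the trivalent vertices, and direct
it towards the first leg. Put a copy of $s$ on each internal edge outside the
tree, and on the second leg. Read every vertex as the commutator of its two
inputs, taken in the order given by its orientation. The first leg then carries
an iterated commutator of ends of arrows. Place it on the line, followed by the
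free end of the copy of $s$ on the second leg.

\begin{lem}
The map $\Gamma:F_{2+2m}\to\vA$ is well defined. For $m=0$ it is the
composition of $\av$ with the usual map $F_2\to\cA$.
\end{lem}

\begin{proof}
Suppose that two directed spanning trees differ in the outgoing edge of a
single vertex. Write $s=s'\otimes s''$. The two expressions differ by the
replacement of $[x,s']\otimes s''$ with $s'\otimes[s'',x]$, so they agree by
\eqref{eqInv}. Any two trees are connected by such changes: go through the
vertices in order of their distance from the root in the second tree, and give
each of them its outgoing edge in that tree. The AS relation is clear. The IHX
relation is the Jacobi identity, if the tree is chosen to contain the middle
edge. For $m=0$ the construction is the expansion of $D$ by the STU relation.
\end{proof}

Let $\cQ$ be the quotient of $\bigoplus_{m\ge0}F_{2+2m}$ by the following
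relations. A diagram is antisymmetric in each pair of legs, and symmetric under
permutations of the pairs. For $D\in F_{2+2m+3}$, the substitution of
\eqref{eqYB} in the last three legs gives zero. Here the term $[\![a,a]\!]$
gives three diagrams with $m+2$ pairs, each with one new vertex, and the term
$[s_{13},s_{23}]$ joins the three legs at a new vertex. The relations are
$\Lambda$-linear, so $\cQ$ is a $\Lambda$-module, and $\Gamma$ factors through
it.

\subsection{Linear Forms as Integrals}
Gluing $D\in\bar F_n$ to a diagram $X$ with $n$ legs and no closed components
gives an element $\lambda\theta\in\bar F_0$. Put
$\la D,\val X\ra=\chi(\lambda)$.

This number depends only on $\val X$. Indeed, delete a trivalent vertex from
$D$, glue $X$, and antisymmetrize the three free legs. If the result is
connected, it equals $\lambda$ by (V1). If not, it has a component with one
leg, and then both its value and $\lambda$ are zero. In either case its value
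is $\chi(\lambda)\Gf$. So we have a pairing $\bar F_n\times V_n\to\kk$, and
$\la D,\val D'\ra=\la D',\val D\ra$ for $D,D'\in\bar F_n$.

For $D\in\bar F_{n+3}$, let $D^\circ\in\bar F_n$ be obtained by joining the
first three legs at a new vertex. In the notation of Proposition
\ref{rigid}(b), we have $\la Z^\circ,x\ra=1$. Therefore
\begin{equation}\label{eqND}
\text{if $x\in V_n$ and $\la D,x\ra=0$ for all $D\in\bar F_n$, then $x=0$.}
\end{equation}

Call an element of a $\bar\Lambda$-module {\it negligible\/} if it is
annihilated by some $\lambda\in\bar\Lambda$ with $\chi(\lambda)\ne0$. Such
elements form a submodule.

\begin{lem}\label{repr}
Let $\eta$ be a linear form on $\bar F_n$ which vanishes on negligible
elements. Then there is a unique invariant tensor $\mu\in\fd^{\otimes n}$ such
that $\Gf\otimes\mu\in V_{n+3}$ and
$$\eta(D^\circ)=\la D,\Gf\otimes\mu\ra\quad\text{for all }D\in\bar F_{n+3}.$$
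\end{lem}

\begin{proof}
If $\val D=0$, then $D^\circ$ is negligible, since the element $\lambda$ of
Proposition \ref{rigid}(a) may be inserted at the new vertex. So
$\eta(D^\circ)$ is a linear function of $\val D$. The space $V_{n+3}$ is
finite-dimensional, so by \eqref{eqND} there is $Z\in\bar F_{n+3}$ with
$$\eta(D^\circ)=\la Z,\val D\ra=\la D,z\ra,\qquad z=\val Z.$$
Again by \eqref{eqND}, the tensor $z$ is unique.

For $D\in\bar F_{n+6}$ we have $\eta(D^{\circ\circ})=\la D,\Gf\otimes z\ra$.
The left side does not change if the first two triples of legs of $D$ are
interchanged. By \eqref{eqND}, the tensor $\Gf\otimes z$ has the same symmetry.
This means that $z=\Gf\otimes\mu$.
\end{proof}

\subsection{An Odd Symmetry Without Fixed Points}
Now read \eqref{eqYB} as an equation for $a\in\bigwedge^2\fd$, with $s$ the
Casimir tensor. Let $\mathcal Y$ be the quotient of the superalgebra of
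polynomial functions on $\bigwedge^2\fd$ by the ideal generated by the
components of this equation. The superalgebra $\fd$ acts on $\mathcal Y$ by
derivations.

Let $Q_\pm\in\fd$ be root vectors for $\pm(\Ge_1+\Ge_2+\Ge_3)$. Put
$z=[Q_+,Q_-]$, $u=Q_++Q_-$ and $v=Q_+-Q_-$. Then
$$[u,u]=2z,\qquad[v,v]=-2z,\qquad[u,v]=0.$$
The element $z$ lies in the Cartan subalgebra. Its eigenvalues on the odd part
of $\fd$ are a fixed non-zero multiple of $\pm\alpha\pm\beta\pm\gamma$, so its
kernel there is spanned by $u$ and $v$.

\begin{lem}\label{nofix}
No even solution $a$ of \eqref{eqYB} is annihilated by $u$.
\end{lem}

\begin{proof}
The metric turns $a$ into an even skew-adjoint operator $A$ on $\fd$, and
\eqref{eqYB} into the modified Yang--Baxter equation
$$[Ax,Ay]-A([Ax,y]+[x,Ay])=-[x,y].$$
Suppose that $A$ commutes with $\ad u$. Then it commutes with
$\ad z=(\ad u)^2$, so it preserves the plane spanned by $u,v$. It also
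preserves the kernel $\kk v$ of $\ad u$ in this plane. The metric is symplectic
on the plane, so $A$ has trace zero there. Thus
$$Av=cv,\qquad Au=-cu+bv,\qquad Az=\tfrac12[u,Au]=-cz.$$
The equation for $(x,y)=(v,v)$, $(u,v)$ and $(u,u)$ gives, respectively,
$$3c^2=-1,\qquad bc=0,\qquad b^2+c^2=1.$$
These are incompatible.
\end{proof}

\begin{lem}\label{exact}
There is $g\in\mathcal Y$ with $u\cdot g=1$.
\end{lem}

\begin{proof}
Let $\xi_i$ be the odd linear coordinates on $\bigwedge^2\fd$. By Lemma
\ref{nofix}, the even functions $u\cdot\xi_i$ have no common zero among the
solutions. By the Nullstellensatz, $1=\sum g_i\,(u\cdot\xi_i)$ with even
$g_i\in\mathcal Y$. Put $\xi=\sum g_i\xi_i$. Then $u\cdot\xi\equiv1$ modulo the
ideal generated by the odd elements, which is nilpotent and stable under $z$.
Since $z$ acts diagonalizably and commutes with $u$, we may replace $\xi$ by
its component annihilated by $z$. Then $u\cdot\xi$ is invertible, and
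$u\cdot(u\cdot\xi)=z\cdot\xi=0$. Take $g=\xi/(u\cdot\xi)$.
\end{proof}

\subsection{Proof of Theorem \ref{kernel}}
We first show that $\kappa$ is negligible in $\bar\cQ$. Otherwise there is a
linear form $\eta$ on $\bar\cQ$ which vanishes on negligible elements and has
$\eta(\kappa)=1$. Lemma \ref{repr}, applied to its pull-back to
$\bar F_{2+2m}$, gives invariant tensors $\mu_m\in\fd^{\otimes(2+2m)}$.

Write the defining relations of $\cQ$ for diagrams of the form $D^\circ$, and
apply $\eta$ and \eqref{eqND}. The symmetry relations show that
$\mu_m\in\fd\otimes\fd\otimes S^m(\bigwedge^2\fd)$. So $\mu_m$ can be contracted
with polynomials of degree $m$ on $\bigwedge^2\fd$, and together these tensors
define a map from all polynomials to $\fd\otimes\fd$. The remaining relation
says that this map kills the product of any polynomial with any component of
\eqref{eqYB}. We obtain a map of $\fd$-modules
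$$\mu:\mathcal Y\to\fd\otimes\fd,\qquad\mu(1)=\mu_0.$$

The diagram $x_3$ is a cube with a vertex deleted, and it stays connected when
the opposite vertex is deleted too. So $x_3\kappa=D^\circ$ for some $D\in F_5$.
As $\eta(x_3\kappa)=\chi(x_3)\ne0$, we have $\mu_0\ne0$. Since $\fd$ is simple,
$\mu_0$ is a non-zero multiple of the Casimir tensor. The metric takes the
Casimir tensor to the superdimension of $\fd$, which is $1$. On the other hand,
$\mu_0=u\cdot\mu(g)$ by Lemma \ref{exact}, and the metric, being invariant,
vanishes on such an element. This is a contradiction.

Thus $\chi$ does not vanish on the annihilator of $\kappa\in\bar\cQ$ in
$\bar\Lambda$. This is a statement of linear algebra, so it remains true when
$\kk$ is replaced, in the definition of $\bar\cQ$ and $\bar\Lambda$, by its
subfield $\Q(\chi(x_3),\chi(x_5))$. Clearing denominators, we find
$\lambda\in\Lambda$ with $\chi(\lambda)\ne0$ and $\lambda\kappa\in t\cQ$. By
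(V3),
$$P\lambda\kappa=0\ \text{ in }\cQ,\qquad\chi(P\lambda)\ne0.$$

Let $\lambda_0$ be a homogeneous component of $P\lambda$ with
$\chi(\lambda_0)\ne0$. Multiply the last relation by $x_3^ix_5^j$ and apply
$\Gamma$. Since $\av$ preserves the degree,
$$\av(x_3^ix_5^j\lambda_0\kappa)=0\quad\text{for all }i,j\ge0.$$
The elements $x_3^ix_5^j\lambda_0$ are non-zero, because $\chi$ does not vanish
on them, and their degrees cover all sufficiently large integers. By (V1), the
elements $x_3^ix_5^j\lambda_0\kappa$ are non-zero in $F_2$. Finally, $F_2$
embeds in the primitive part of $\cA$ by \cite{BN}.\qed

\section{From Arrow Diagrams to Knots}\label{sKnots}

Theorem \ref{kernel} at once excludes an extension of the same degree. To
exclude extensions of higher degree we need an analogue of the Kontsevich
integral for $\cK$. It is provided by known results, in the way proposed by
Haviv \cite{Ha} and Brochier \cite{Br}.

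\subsection{The Graded Quotients}
Let $\vA_n$ be the part of $\vA$ with $n$ arrows. The next lemma is the framed
version of an observation of \cite{GPV}.

\begin{lem}\label{gr}
There is a surjection $\vA_n\to\Q\otimes(\cJ_n/\cJ_{n+1})$ which takes an arrow
diagram to any knot diagram realizing it with $n$ positive semi-virtual
crossings and no real ones.
\end{lem}

\begin{proof}
Modulo $\cJ_{n+1}$, all real crossings in a diagram with $n$ semi-virtual
crossings can be made virtual. An arc with only virtual crossings can be moved
by any regular homotopy. So, by the Whitney--Graustein theorem, the class of
such a diagram is determined by its signed arrow diagram and by the rotation
numbers of the arcs between the semi-virtual crossings. The sum of these
numbers is zero.

Consider a bigon as in the second Reidemeister move. Make one of its corners
semi-virtual and the other virtual, in the two possible ways. By that move, the
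sum of the two diagrams is zero modulo $\cJ_{n+1}$.

Now let a strand spiral so that it crosses another, straight strand three
times, making a full turn between the first crossing and the third. Let $D_i$
be the diagram in which the $i$-th of these crossings is semi-virtual and the
other two are virtual, with the same strand on top for all $i$. By the previous
paragraph, $D_1\equiv-D_2\equiv D_3$. So a full turn can be carried through a
semi-virtual crossing, and the rotation numbers of the arcs do not matter.

The bigon relation now says that changing the sign of an arrow changes the sign
of the class. The lowest order part of the third Reidemeister move is the
$6T$-relation.
\end{proof}

\subsection{The Etingof--Kazhdan Expansion}
Fix a rational Drinfeld associator $\Phi$. It makes chord diagrams on oriented
$1$-manifolds into a ribbon category. The resulting invariant of long knots is
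the Kontsevich integral $Z$, with values in the completion of $\cA$, see
\cite{LMu}.

\begin{prop}\label{EK}
There is an invariant $\vec Z$ of framed virtual knots, with values in the
completion of $\vA$, such that $\vec Z(K)=\av Z(K)$ for classical $K$. If
$x\in\Q[\cK]$ and $\vec Z(x)$ vanishes in degrees at most $n$, then
$x\in\Q\otimes\cJ_{n+1}$.
\end{prop}

\begin{proof}
By the theorem of Etingof and Kazhdan \cite{EK}, in the universal form proved
by Enriquez \cite{En}, there is a series $J=1+\cdots$ of arrow diagrams on two
strands such that, modulo the $6T$-relation,
$$(J^{2,3}J^{1,23})^{-1}J^{1,2}J^{12,3}=\Phi(s_{12},s_{23}),\qquad
J^{2,1}e^{s_{12}/2}J^{-1}=1+r_{12}+\cdots.$$
Here a double superscript denotes the doubling of a strand. Arrow diagrams on
oriented $1$-manifolds form a strict symmetric monoidal category. By
\eqref{eqInv}, the cablings of $J$ commute with averaged chord diagrams on
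either group of strands. So the first equation says that $J$ makes $\av$ a
strong monoidal functor from the ribbon category of chord diagrams to this
category.

Brochier \cite{Br} proved that for any strong monoidal functor from a ribbon
category to a strict symmetric one, its composition with the
Reshetikhin--Turaev functor extends to rotational virtual tangles, with a
virtual crossing going to the symmetry. Let $\vec Z$ be this extension.

By the second equation, a positive semi-virtual crossing goes to an arrow plus
terms of higher degree. Cups and caps go to plain arcs plus terms of positive
degree. Hence $\vec Z(\cJ_i)$ lies in degrees at least $i$, and the induced map
$\Q\otimes(\cJ_i/\cJ_{i+1})\to\vA_i$ is a left inverse to the surjection of
Lemma \ref{gr}. So this map is injective. The last assertion follows by
induction on $i\le n$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
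Let $D\in\cA$ be a non-zero primitive element of degree $d\ge2$ with
$\av D=0$, as given by Theorem \ref{kernel}. The algebra $\cA$ is the symmetric
algebra of its primitive part. Choose a linear form $\eta$ on its part of
degree $d$ which vanishes on products and has $\eta(D)=1$. Then
$v=\eta\circ Z=\eta\circ\log Z$ is a Vassiliev invariant of degree $d$, and it
is additive under connected sum.

We may assume that $n\ge d$. Truncated at degree $n$, the invariant $\log Z$ of
zero-framed knots is additive and takes values in the space of primitive
elements of degrees $2,\dots,n$. By Kontsevich's theorem (see \cite{BN}), its
values span this space. They form a subgroup, since knots modulo invariants of
degree at most $n$ form a group, by Goussarov's theorem \cite{Go}. So there are
a knot $K_0$ and an integer $m\ne0$ such that $\log Z(K_0)=mD$ up to degree
$n$. Then $v(K_0)=m$, and $\vec Z(K_0)=\av Z(K_0)=1$ up to degree $n$.

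By Proposition \ref{EK}, the element $x=K_0-1$ of the ring $\Z[\cK]/\cJ_{n+1}$
is annihilated by a positive integer $M$. Making all crossings of $K_0$ virtual
gives the trivial element of $\cK$, so $x\in\cJ_1$ and $x^{n+1}=0$. For
$1\le i\le n$ the binomial coefficient $\binom{M\,n!}{i}$ is divisible by $M$.
Hence $(1+x)^{M\,n!}=1$.

Let $K$ be the connected sum of $M\,n!$ copies of $K_0$. Then
$K-1\in\cJ_{n+1}$, so no invariant of degree at most $n$ distinguishes $K$ from
the unknot, whereas $v(K)=mM\,n!\ne0$.\qed

\begin{thebibliography}{CSUW}

\bibitem[BN]{BN} D. Bar-Natan, {\it On the Vassiliev knot invariants},
Topology {\bf34} (1995), 423--472.

\bibitem[BHLR]{BHLR} D. Bar-Natan, I. Halacheva, L. Leung and F. Roukema,
{\it Some dimensions of spaces of finite type invariants of virtual knots},
Experiment. Math. {\bf20} (2011), 282--287.

\bibitem[Br]{Br} A. Brochier, {\it Virtual tangles and fiber functors},
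J. Knot Theory Ramifications {\bf28} (2019); arXiv:1602.03080.

\bibitem[CSUW]{CSUW} A. M. Cohen, A. Steinbach, R. Ushirobira and D. Wales,
{\it Lie algebras generated by extremal elements}, J. Algebra {\bf236} (2001),
122--154.

\bibitem[En]{En} B. Enriquez, {\it A cohomological construction of quantization
functors of Lie bialgebras}, Adv. Math. {\bf197} (2005), 430--479.

\bibitem[EK]{EK} P. Etingof and D. Kazhdan, {\it Quantization of Lie
bialgebras, I}, Selecta Math. {\bf2} (1996), 1--41.

\bibitem[GKP]{GKP} N. Geer, J. Kujawa and B. Patureau-Mirand, {\it Generalized
trace and modified dimension functions on ribbon categories}, Selecta Math.
{\bf17} (2011), 453--504.

\bibitem[Go]{Go} M. Goussarov, {\it On $n$-equivalence of knots and invariants
of finite degree}, Topology of Manifolds and Varieties, Adv. Soviet Math.
{\bf18} (1994), 173--192.

\bibitem[GPV]{GPV} M. Goussarov, M. Polyak and O. Viro, {\it Finite-type
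invariants of classical and virtual knots}, Topology {\bf39} (2000),
1045--1068.

\bibitem[Ha]{Ha} A. Haviv, {\it Towards a diagrammatic analogue of the
Reshetikhin--Turaev link invariants}, arXiv:math/0211031.

\bibitem[HV]{HV} V. Hinich and A. Vaintrob, {\it Cyclic operads and algebra of
chord diagrams}, Selecta Math. {\bf8} (2002), 237--282.

\bibitem[IKT]{IKT} N. Ito, Y. Kotorii and M. Takamura, {\it
Goussarov--Polyak--Viro conjecture for degree three case}, arXiv:1905.01418.

\bibitem[Kac]{Kac} V. G. Kac, {\it Representations of classical Lie
superalgebras}, Lecture Notes in Math. {\bf676}, Springer, 1978, 597--626.

\bibitem[Ka]{Ka} L. H. Kauffman, {\it Rotational virtual knots and quantum link
invariants}, J. Knot Theory Ramifications {\bf24} (2015).

\bibitem[KMS]{KMS} D. Khudoteplov, A. Morozov and A. Sleptsov, {\it Can
Yang--Baxter imply Lie algebra?}, arXiv:2503.13437.

\bibitem[Kn]{Kn} J. A. Kneissler, {\it The number of primitive Vassiliev
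invariants up to degree twelve}, arXiv:q-alg/9706022.

\bibitem[LMa]{LMa} J. M. Landsberg and L. Manivel, {\it A universal dimension
formula for complex simple Lie algebras}, Adv. Math. {\bf201} (2006), 379--407.

\bibitem[LMu]{LMu} T. Q. T. Le and J. Murakami, {\it The universal
Vassiliev--Kontsevich invariant for framed oriented links}, Compositio Math.
{\bf102} (1996), 41--64.

\bibitem[Li]{Li} J. Lieberum, {\it On Vassiliev invariants not coming from
semisimple Lie algebras}, J. Knot Theory Ramifications {\bf8} (1999), 659--666.

\bibitem[Oh]{Oh} T. Ohtsuki (ed.), {\it Problems on invariants of knots and
3-manifolds}, Geom. Topol. Monogr. {\bf4} (2002), 377--572.

\bibitem[PM]{PM} B. Patureau-Mirand, {\it Noninjectivity of the ``hair'' map},
Algebr. Geom. Topol. {\bf12} (2012), 415--420.

\bibitem[Po]{Po} M. Polyak, {\it On the algebra of arrow diagrams}, Lett. Math.
Phys. {\bf51} (2000), 275--291.

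\bibitem[SZ]{SZ} A. Schwarz and O. Zaboronsky, {\it Supersymmetry and
localization}, Comm. Math. Phys. {\bf183} (1997), 463--476.

\bibitem[Vo]{Vo} P. Vogel, {\it Algebraic structures on modules of diagrams},
J. Pure Appl. Algebra {\bf215} (2011), 1292--1339.

\bibitem[We]{We} H. Weyl, {\it The Classical Groups}, Princeton University
Press, 1946.

\end{thebibliography}

\end{document}
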